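\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{corollary}[theorem]{\bf Corollary}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\U}{\operatorname{U}}

\title[A uniform Jordan theorem for diffeomorphism groups]
{A uniform Jordan theorem for diffeomorphism groups,
without the classification of finite simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57S17, 20D25, 20F50}

\begin{document}

\begin{abstract}
We prove that a finite group acting smoothly and effectively on a connected
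$n$-dimensional manifold, and trivially on its integral homology, has a
nilpotent normal subgroup whose index is bounded in terms of $n$ alone.
No compactness or finiteness condition is imposed on the manifold.
If the manifold is compact and has nonzero Euler characteristic, we obtain
an abelian subgroup, and an almost fixed point theorem for $p$-groups, again
with constants depending only on $n$. The proofs do not use the classification
of finite simple groups. In particular they give a classification-free proof
of Ghys's revised conjecture on finite groups of diffeomorphisms. This answers,
for smooth actions, a question raised by Csik\'os, Pyber and Szab\'o and by
Mundet i Riera.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
The general theorems on large finite groups of symmetries of a manifold $X$
describe a subgroup whose index is bounded in terms of $X$. They say nothing
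when $X$ ranges over all manifolds of a given dimension, and indeed every
finite group acts effectively on some closed surface. We show in this paper
that the action on homology accounts for all the dependence on $X$. The kernel
of that action obeys a Jordan type theorem with one constant for each dimension.

Manifolds and actions will be smooth. Manifolds are second countable, they may
have boundary, and they need not be compact or have finitely generated homology.
We call an action on $X$ {\it homologically trivial} if the induced action on
$H_*(X;\ZZ)$ is trivial. This is the case, for example, if each element of the
group is homotopic to the identity.

\begin{theorem}
\label{thm:main}
For every $n$ there is a constant $C(n)$ with the following property.
Let $G$ be a finite group with an effective and homologically trivial action
on a connected $n$-dimensional manifold. Then $G$ has a nilpotent normal
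subgroup of index at most $C(n)$, and every subgroup of $G$ can be generated
by $C(n)$ elements.
\end{theorem}

In particular, with finitely many exceptions in each dimension, a nonabelian
finite simple group that acts effectively on a connected manifold acts
faithfully on its homology.

The examples on $T^2\times S^2$ in \cite{CPS1} show that ``nilpotent'' cannot be
replaced by ``abelian''. Nor can integral homology be replaced by rational
homology, since every finite group acts freely on a rational homology
$3$-sphere \cite{CL}.

\begin{theorem}
\label{thm:Euler}
For every $n$ there is a constant $C'(n)$ with the following property.
Let $G$ be a finite group with an effective and homologically trivial action
on a compact connected $n$-dimensional manifold $X$ such that $\chi(X)\neq0$.
Then:
\begin{enumerate}
\item for every prime $p$ and every $p$-subgroup $P\leq G$ there is a point
$x\in X$ whose stabilizer satisfies $[P:P_x]\leq C'(n)$;
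\item $G$ has an abelian subgroup of index at most $C'(n)$ which can be
generated by $\lfloor n/2\rfloor$ elements.
\end{enumerate}
\end{theorem}

Neither proof uses the classification of finite simple groups (CFSG).
If $H_*(X;\ZZ)$ is finitely generated then, by Minkowski's theorem, the orders
of the finite subgroups of $\Aut(H_*(X;\ZZ))$ have a maximum $m(X)$.
So we obtain the following, also without CFSG.

\begin{corollary}
\label{cor:Ghys}
Let $X$ be a connected $n$-dimensional manifold with $H_*(X;\ZZ)$ finitely
generated. Every finite subgroup of $\Diff(X)$ has a nilpotent normal subgroup
of index at most $C(n)\,m(X)$.
\end{corollary}

\subsection{Jordan property}
A group is {\it Jordan} if its finite subgroups have abelian subgroups of
bounded index. Jordan \cite{J} proved this for $\GL(n,\CC)$, and Ghys asked
whether it holds for diffeomorphism groups of closed manifolds.
Mundet i Riera proved it for homology spheres and for manifolds with nonzero
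Euler characteristic \cite{M19}. His paper \cite{M22}, which is our starting
point, studies these cases for continuous actions, together with the existence
of points whose stabilizer has bounded index. After the counterexample in
\cite{CPS1}, Ghys conjectured that there is always a nilpotent subgroup of
bounded index. This was proved by Csik\'os, Pyber and Szab\'o \cite{CPS2}, who
work in the wider setting of continuous actions.

In these works the constants depend on $H_*(X;\ZZ)$ even after one has passed
to a homologically trivial subgroup. For example, ranks are bounded through the
theorem of Mann and Su, in terms of Betti numbers, and the bound on $[P:P_x]$ in
\cite[Lemma 2.1]{M22} is $|\chi(X)|$.

Restrictions on homologically trivial actions which do not depend on the
manifold were known in special situations. In dimension $2$ they go back to
Hurwitz. McCooey \cite{McC} treated closed $4$-manifolds with $H_1=0$ and
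$b_2\geq3$, and Browder \cite{Br} bounded the rank of elementary abelian groups
acting freely. In algebraic geometry, Jordan constants depending only on the
dimension exist for the identity components of automorphism groups of
projective varieties \cite{MZ}. Theorem \ref{thm:main} gives a counterpart of
that result for the identity component of $\Diff(X)$.

\subsection{Avoiding the classification}
The theorems quoted from \cite{M19,M22,CPS2} depend on CFSG, through a
reduction to very simple soluble groups due to Mundet i Riera and Turull
\cite{MT} and to Csik\'os, Pyber and Szab\'o \cite[Theorem 1.7]{CPS2}.
Whether CFSG can be avoided was asked in \cite[\S1]{CPS2} and in
\cite[Question 2.3]{M23}.

Given natural numbers $r,e$, let $\cC(r,e)$ be the class of finite groups $G$
such that, for every prime $p$ and every $p$-subgroup $P\leq G$:
\begin{enumerate}
\item[(a)] $P$ can be generated by $r$ elements;
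\item[(b)] if $g\in N_G(P)$ has order prime to $p$, then $g^e$ centralizes $P$.
\end{enumerate}
We denote by $F(G)$ the Fitting subgroup of $G$, that is, its largest nilpotent
normal subgroup.

\begin{theorem}
\label{thm:groups}
The index $[G:F(G)]$ is bounded on each class $\cC(r,e)$.
\end{theorem}

Up to its formulation this is the reduction theorem of \cite{CPS2}, and what is
new is a proof without CFSG. We first show that a simple group satisfying (a),
whose proper subgroups have nilpotent normal subgroups of bounded index, has
bounded order. Here we adapt the class equation in Jordan's original proof
\cite{J}; see \cite{Breu} for a modern account, and \cite{LP} for related
counting arguments. If $\cC(r,e)$ contained infinitely many nonabelian simple
groups, this would allow us to build an infinite ascending chain of quasisimple
groups. Its union would contradict a theorem of Shunkov.

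Corollary \ref{cor:Ghys} reduces the Jordan property of $\Diff(X)$ to the case
of $p$-groups. Together with the results on $p$-groups in
\cite[Lemma 2.1 and \S3]{M22}, it also removes CFSG from the theorems of
\cite{M19} on homology spheres and on manifolds with nonzero Euler
characteristic. Thus all parts of \cite[Question 2.3]{M23} have a positive
answer for smooth actions.

\subsection{Limitations}
Smoothness is used in an essential way in Lemma \ref{lemma:frames}, and we make
no claim on continuous actions. A compactness argument prevents us from giving
an explicit value of $C(n)$. We do not know whether part (1) of
Theorem \ref{thm:Euler} holds for groups whose order is not a prime power.
Finally, although the proofs avoid CFSG they are not elementary, because of
the first of the results below.

\subsection{Some tools}
A group has {\it finite rank} if there is some $r$ such that all its finitely
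generated subgroups can be generated by $r$ elements.

\begin{theorem}[Shunkov \cite{Sh}]
\label{thm:Shunkov}
A locally finite group whose abelian subgroups have finite rank contains a
locally soluble subgroup of finite index.
\end{theorem}

This theorem dates from 1971. It does not depend on CFSG, although it relies on
deep facts such as the odd order theorem. It was generalized by Belyaev
\cite{Be}. We also need three classical facts on $p$-groups.

\begin{theorem}
\label{thm:p-groups}
Let $P$ be a finite $p$-group.
\begin{enumerate}
\item If every abelian subgroup of $P$ can be generated by $m$ elements, then
$P$ can be generated by a number of elements depending only on $m$.
\item Let $A$ be maximal among the abelian normal subgroups of $P$ of exponent
dividing $p^2$. Every element of order $p$ in $C_P(A)$ belongs to $A$.
\item There is a characteristic subgroup $Q\leq P$ such that $Q/Z(Q)$ is
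elementary abelian and every nontrivial automorphism of $P$ of order prime to
$p$ is nontrivial on $Q$.
\end{enumerate}
\end{theorem}

Statement (1) is due to Thompson for odd $p$ \cite[III.12.3]{Hu}; see \cite{Ma}
for $p=2$. Statement (2) is due to Alperin \cite{Al}, and (3) is Thompson's
critical subgroup theorem \cite[Theorem 5.3.11]{Go}.

We say that a $G$-module is {\it $\ell$-unipotent} if it has a filtration by
submodules with at most $\ell$ successive quotients, on each of which $G$ acts
trivially. This property passes to subquotients of the module and to subgroups
of $G$.

\subsection{Contents}
In Section \ref{s:free} we show that the groups in Theorem \ref{thm:main} belong
to a class $\cC(r,e)$ which depends only on $n$. Section \ref{s:groups} contains
the arguments on finite groups, and Section \ref{s:fixed} deals with almost fixed
points. The theorems are proved in Section \ref{s:proofs}.

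\section{Free actions and $p$-subgroups}
\label{s:free}

By a {\it free $G$-complex} we mean a connected CW complex $Y$ which is a regular
covering of a CW complex, with deck group $G$ and with the lifted cell structure.
Its cellular chain groups are free $\ZZ G$-modules, possibly of infinite rank.
We use the standard device of passing to a frame bundle to make an action free.

\begin{lemma}
\label{lemma:frames}
Let $G$ be a finite group with an effective and homologically trivial action on
a connected $n$-dimensional manifold $X$. There is a free $G$-complex $Y$ of
dimension $n+n^2$ such that $H_*(Y;\ZZ)$ is $(n+1)$-unipotent.
\end{lemma}
\begin{proof}
Replacing $X$ by its interior we may assume that it has no boundary. Choose an
invariant Riemannian metric and let $Y\to X$ be the principal $\U(n)$-bundle of
unitary frames of $TX\otimes\CC$. An isometry of a connected manifold which fixes
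a point and its tangent space is the identity, so $G$ acts freely on the
connected manifold $Y$. Lift to $Y$ a triangulation of $Y/G$.

Since $\U(n)$ is connected, the homology of each fiber is canonically isomorphic
to $H_*(\U(n);\ZZ)$, and $G$ respects these isomorphisms because it commutes with
$\U(n)$. This homology is torsion free, so the Serre spectral sequence has
$$E^2_{ij}=H_i(X;\ZZ)\otimes H_j(\U(n);\ZZ),$$
with trivial action of $G$. Only the columns $0\leq i\leq n$ can be nonzero,
and the lemma follows.
\end{proof}

The next lemma is an application of Browder's argument in \cite{Br}.

\begin{lemma}
\label{lemma:rank}
Let $E=(\ZZ/p)^m$ and let $Y$ be a free $E$-complex of dimension $d$ such that
$H_*(Y;\ZZ)$ is $\ell$-unipotent. Then $m\leq d\ell$.
\end{lemma}
\begin{proof}
By the K\"unneth formula, $p$ annihilates $H_i(E;\ZZ)$ for $i>0$. By the universal
coefficient theorem it annihilates $H^i(E;V)$ for $i\geq2$ and every trivial
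module $V$. Hence $p^\ell$ annihilates $H^{j+1}(E;H_j(Y;\ZZ))$ for $j\geq1$.

The chain complex of $Y$ is bounded and free, so its Tate hypercohomology
vanishes. Thus the spectral sequence
$E_2^{i,-j}=\widehat H^i(E;H_j(Y;\ZZ))$ converges to zero. No differential
arrives at $E_2^{0,0}=\ZZ/p^m$. Those that leave it take values in subquotients
of $H^{j+1}(E;H_j(Y;\ZZ))$ with $1\leq j\leq d$. Therefore $p^{d\ell}$
annihilates $\ZZ/p^m$.
\end{proof}

To bound the action of a normalizer we compare eigenvalues in a spectral
sequence, as in \cite{CPS2}. Restricting to a shifted cyclic subgroup in the
sense of Carlson \cite{Ca} allows us to treat one eigenvalue at a time, and gives
a bound in which only the dimension appears.

\begin{lemma}
\label{lemma:eigenvalues}
Let $G$ be a finite group and let $Y$ be a free $G$-complex of dimension $d$.
Let $E\leq G$ be an elementary abelian $p$-subgroup. Suppose that $g\in N_G(E)$
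has order prime to $p$ and acts trivially on $H_*(Y;\FF_p)$. Then $g^{(d+1)!}$
centralizes $E$.
\end{lemma}
\begin{proof}
Let $k$ be an algebraic closure of $\FF_p$ and let $J\subset kE$ be the
augmentation ideal. Conjugation by $g$ is diagonalizable on $J$ and on
$J/J^2\simeq E\otimes k$. It suffices to prove that each eigenvalue $\lambda$ on
$J/J^2$ has order at most $d+1$.

Choose $u\in J\setminus J^2$ with $gug^{-1}=\lambda u$. If
$u=u_1,\dots,u_m\in J$ project to a basis of $J/J^2$, then
$kE=k[u_1,\dots,u_m]/(u_1^p,\dots,u_m^p)$. So $kE$ is free over its subalgebra
$A=k[u]/(u^p)$, and $C=C_*(Y;k)$ is a complex of free $A$-modules. Decompose $C$
into eigenspaces of $g$, and call the eigenvalues {\it weights}. Multiplication by
$u$ multiplies weights by $\lambda$.

Let $R$ be the free resolution of $k$ over $A$ given by $R_i=Ae_i$ and
$$\partial e_{2i+1}=ue_{2i},\qquad \partial e_{2i+2}=u^{p-1}e_{2i+1}.$$
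Assign to $e_i$ the weight $w_i$, where $w_{2i}=\lambda^{pi}$ and
$w_{2i+1}=\lambda^{pi+1}$. Both differentials of the double complex $R\otimes_AC$
preserve weights. Since $C$ is free over $A$, we obtain a spectral sequence
$$E^1_{ij}=e_i\otimes H_j(Y;k)\ \Longrightarrow\ H_{i+j}(k\otimes_AC),$$
whose limit vanishes in degrees greater than $d$. By hypothesis the $i$-th column
has weight $w_i$. Also $E^2_{i0}\simeq k$ for all $i\geq0$, because $u$
annihilates $H_0(Y;k)=k$. For each $i>d$ some differential leaving the position
$(i,0)$ must be nonzero, and so
$$w_i=w_{i-s}\qquad\text{for some }2\leq s\leq d+1.$$

Apply this to an even value of $i$ and to an odd one, and let $s,s'$ be the
resulting numbers. If one of them is even, say equal to $2c$, then
$\lambda^{pc}=1$. Otherwise $s=2a-1$ and $s'=2b+1$, and the two relations read
$\lambda^{pa}=\lambda$ and $\lambda^{pb}=\lambda^{-1}$. Then $\lambda^{pc}=1$ for
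$c=a+b=(s+s')/2$. In both cases $1\leq c\leq d+1$, and $\lambda^c=1$ because $k$
has characteristic $p$.
\end{proof}

The passage to arbitrary $p$-subgroups follows the method of \cite{CPS2}, which
consists in dividing by a central subgroup.

\begin{lemma}
\label{lemma:automizer}
Let $G$ and $Y$ be as in Lemma \ref{lemma:eigenvalues}, and let $P\leq G$ be a
$p$-subgroup. Suppose that $g\in N_G(P)$ has order prime to $p$ and acts trivially
on $H_*(Y;\FF_p)$. Then $g^e$ centralizes $P$, where $e=((d+1)!)^2$.
\end{lemma}
\begin{proof}
Let $Q\leq P$ be given by Theorem \ref{thm:p-groups}(3), and let $Z=Z(Q)$.
By Lemma \ref{lemma:eigenvalues}, $h=g^{(d+1)!}$ centralizes the elements of order
$p$ of the abelian group $Z$. Hence it centralizes $Z$ \cite[Theorem 5.2.4]{Go}.
So $h$ acts trivially on the second page of the spectral sequence
$$H_i(Z;H_j(Y;\FF_p))\ \Longrightarrow\ H_{i+j}(Y/Z;\FF_p).$$
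Its action on $H_*(Y/Z;\FF_p)$ is therefore unipotent, and it is trivial because
the order of $h$ is prime to $p$. Lemma \ref{lemma:eigenvalues}, applied to the
free $N_G(Z)/Z$-complex $Y/Z$, shows that $g^e=h^{(d+1)!}$ centralizes $Q/Z$.
Since it also centralizes $Z$, it centralizes $Q$ \cite[Theorem 5.3.2]{Go},
and hence $P$.
\end{proof}

\begin{corollary}
\label{cor:class}
For every $n$ there are numbers $r,e$ such that $\cC(r,e)$ contains every finite
group with an effective and homologically trivial action on a connected
$n$-dimensional manifold.
\end{corollary}
\begin{proof}
Take $Y$ as in Lemma \ref{lemma:frames}. Condition (a) follows from
Lemma \ref{lemma:rank} and Theorem \ref{thm:p-groups}(1). By the universal
coefficient theorem $H_*(Y;\FF_p)$ is $2(n+1)$-unipotent, so all elements of order
prime to $p$ act trivially on it. Lemma \ref{lemma:automizer} gives condition (b).
\end{proof}

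\section{Jordan's counting argument}
\label{s:groups}

In this section all groups are finite, and simple groups are nonabelian.
A {\it section} of a group is a quotient of a subgroup. We fix $r$ and $e$, and
we write $\cC=\cC(r,e)$ and $W=e^{r+r^2}$.

\subsection{Reduction to simple groups}

\begin{lemma}
\label{lemma:basic}
\ \begin{enumerate}
\item Every section of a group in $\cC$ belongs to $\cC$.
\item If $G$ satisfies {\rm (a)} and its exponent divides $m$, then
$|G|\leq m^{r+r^2}$.
\item Let $P$ be a normal $p$-subgroup of $G\in\cC$. If $H$ is a quotient of
$G/C_G(P)$ without nontrivial normal $p$-subgroups, then $|H|\leq W!$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The claim is clear for subgroups. Let $N$ be normal in $G\in\cC$, let $U/N$ be
a $p$-subgroup of $G/N$, and let $P$ be a Sylow $p$-subgroup of $U$. Then $P$ maps
onto $U/N$, which gives (a). By the Frattini argument $N_G(P)$ maps onto the
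normalizer of $U/N$. An element of order prime to $p$ in this normalizer lifts to
an element of order prime to $p$ in $N_G(P)$, which gives (b).

(2) Let $P$ be a Sylow $p$-subgroup, of exponent $p^a$, and let $A$ be a maximal
abelian normal subgroup of $P$. Then $|A|\leq p^{ar}$, and $P/A$ embeds in
$\Aut(A)$, whose order is at most $|A|^r$. Hence $|P|\leq p^{a(r+r^2)}$.
Now take the product over all primes.

(3) For $q\neq p$ the Sylow $q$-subgroups of $H$ have exponent dividing $e$, by
(b). So, by (2), a Sylow $p$-subgroup of $H$ has index at most $W$. The action of
$H$ on its cosets is faithful, since the kernel is a normal $p$-subgroup.
\end{proof}

\begin{lemma}
\label{lemma:Fitting}
For every $M$ there is some $M'$ such that, if the nonabelian composition factors
of $G\in\cC$ have order at most $M$, then $[G:F(G)]\leq M'$.
\end{lemma}
\begin{proof}
Let $V$ be a chief factor of $G$. If $V$ is a $p$-group, then $G/C_G(V)$ acts on it
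faithfully and irreducibly, so it has no nontrivial normal $p$-subgroup.
By Lemma \ref{lemma:basic} its order is at most $W!$. Otherwise $V\simeq S^t$ with
$S$ simple. Then $t\leq r$ by (a), so $|G/C_G(V)|\leq(M^r)!$. The Fitting subgroup
is the intersection of the centralizers of the chief factors \cite[III.4.3]{Hu}.
Hence $G/F(G)$ has bounded exponent, and Lemma \ref{lemma:basic}(2) bounds its
order.
\end{proof}

Recall that a group $L$ is {\it quasisimple} if it is perfect and $L/Z(L)$ is
simple. By Schur's theorem on the derived subgroup, $|L|$ is then bounded in terms
of $|L/Z(L)|$.

\begin{lemma}
\label{lemma:lift}
If $G\in\cC$ has a simple section $S$ with $|S|>W!$, then $G$ has a quasisimple
subgroup $L$ such that $L/Z(L)\simeq S$.
\end{lemma}
\begin{proof}
Let $L\leq G$ be minimal among the subgroups having $S$ as a quotient, say
$S\simeq L/N$. No proper subgroup of $L$ maps onto $L/N$. Hence $L$ is perfect and
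$N$ is contained in the Frattini subgroup of $L$, so $N$ is nilpotent. Let $P$ be a
Sylow subgroup of $N$. It is normal in $L$, and Lemma \ref{lemma:basic}(3) shows
that $C_L(P)$ is not contained in $N$. As $C_L(P)$ is normal, it maps onto $L/N$,
and so $C_L(P)=L$. Thus $N=Z(L)$.
\end{proof}

\subsection{Simple groups whose proper subgroups are almost nilpotent}

\begin{theorem}
\label{thm:minimal}
Let $G$ be a simple group satisfying {\rm (a)}. Suppose that $[H:F(H)]\leq M$ for
every proper subgroup $H<G$. Then $|G|$ is bounded in terms of $r$ and $M$.
\end{theorem}

The proof rests on the fact that the maximal subgroups are almost disjoint.

\begin{lemma}
\label{lemma:intersections}
There is a natural number $K$, depending only on $r$ and $M$, such that any two
distinct maximal subgroups $H,H'$ of a group $G$ as in Theorem \ref{thm:minimal}
satisfy $|H\cap H'|\leq K$.
\end{lemma}
\begin{proof}
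Put $k=M+2r^2$ and $m=(4r+1)k+1$. Let $H,H'$ be maximal subgroups. We prove that
$H=H'$ whenever $H\cap H'$ contains an element of prime order $p>M$, or an element
of order $p^m$ for a prime $p\leq M$. Thus, if $H\neq H'$, the exponent of
$H\cap H'$ divides $(M!)^m$, and Lemma \ref{lemma:basic}(2) gives the result.
We will use that, by simplicity, a maximal subgroup of $G$ is the normalizer of
each of its nontrivial normal subgroups.

\medskip
\noindent{\it Large primes.} Let $p>M$. Every proper subgroup of $G$ has a unique
Sylow $p$-subgroup. We claim that distinct Sylow $p$-subgroups of $G$ intersect
trivially. If not, choose distinct ones $P_1,P_2$ with $D=P_1\cap P_2\neq1$ as
large as possible. The Sylow $p$-subgroup of the proper subgroup $N_G(D)$ lies in
a Sylow $p$-subgroup $P_3$ of $G$. For $i=1,2$ the intersection $P_3\cap P_i$
contains $N_{P_i}(D)$, which is larger than $D$. So $P_1=P_3=P_2$, a contradiction.

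Suppose that $p$ divides $|H\cap H'|$, and let $P,P'$ be the Sylow $p$-subgroups of
$H,H'$. Their normalizers are $H$ and $H'$, so they are Sylow subgroups of $G$.
Since $P\cap P'\neq1$ we get $P=P'$ and $H=H'$.

\medskip
\noindent{\it Small primes.} Let $p\leq M$. For $L\leq G$ denote by $L_j$ the
subgroup generated by the $p^j$-th powers of the $p$-elements of $L$. It is
characteristic in $L$, it increases with $L$, and
$$L_{i+j}\leq(L_i)_j\leq L_i.$$

We claim that if $L$ is proper then $L_k$ is a $p$-group in which every element of
order $p$ is central. Let $P$ be the Sylow $p$-subgroup of $F(L)$, and take
$A\leq P$ as in Theorem \ref{thm:p-groups}(2). The $p^M$-th power of any
$p$-element of $L$ belongs to $P$. Also $|A|\leq p^{2r}$, so
$[P:C_P(A)]\leq p^{2r^2}$. Hence $L_k\leq C_P(A)$. The elements of order $p$ of
$C_P(A)$ belong to $A$, and the claim follows. Therefore, for $L$ proper and
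$j\geq k$,
$$E_j(L)=\{x\in L_j\mid x^p=1\}$$
is a characteristic subgroup of $L$, of order at most $p^r$, contained in the
center of $L_k$.

Suppose that $y\in H\cap H'$ has order $p^m$. The element $z=y^{p^{m-1}}$ belongs
to $E_j(H)$ and to $E_j(H')$ for $k\leq j\leq m-1$, so these groups are nontrivial.
The proper subgroup $C=C_G(z)$ contains $H_k$ and $H'_k$, and so $C_k$ contains
$H_{2k}$ and $H'_{2k}$. In particular $E_{2k}(H)\leq E_k(C)$ is centralized by
$C_k$. It follows that
$$H'_{2k}\leq C_k\leq N_G(E_{2k}(H))=H.$$
Hence $H'_{j+2k}\leq H_j$ for every $j$. The same holds with $H$ and $H'$
interchanged, so
$$E_{j+4k}(H)\leq E_{j+2k}(H')\leq E_j(H)\qquad\text{for }j\geq k.$$
The $r+1$ groups $E_j(H)$ with $j=k,5k,\dots,(4r+1)k$ form a descending chain of
nontrivial $p$-groups of order at most $p^r$. Two consecutive ones must coincide.
For the corresponding $j$ the nontrivial group $E_j(H)=E_{j+2k}(H')$ is normal both
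in $H$ and in $H'$, so $H=H'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:minimal}]
Let $K$ be given by Lemma \ref{lemma:intersections}, and put $B=K!$. We may assume
that $|G|>K$. For $L\leq G$ define
$$\alpha(L)=\frac{|\{x\in L : |C_L(x)|>K\}|}{|L|}.$$
The number $1-\alpha(L)$ is the sum of $1/|C_L(x)|$ over the conjugacy classes of
$L$ for which $|C_L(x)|\leq K$. So $B\,\alpha(L)$ is an integer.

Let $x\neq1$ satisfy $|C_G(x)|>K$. There is exactly one maximal subgroup $H$ such
that $x\in H$ and $|C_H(x)|>K$. Indeed, any maximal subgroup $H$ containing
$C_G(x)$ has these properties. If $H'$ has them too, then $H\cap H'$ contains
$C_{H'}(x)$, so $H'=H$.

Let $H_1,\dots,H_t$ represent the conjugacy classes of maximal subgroups of order
greater than $K$. Each $H_i$ has $[G:H_i]$ conjugates, so the previous paragraph
gives
$$\alpha(G)|G|-1=\sum_i[G:H_i]\,\bigl(\alpha(H_i)|H_i|-1\bigr).$$
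Equivalently,
\begin{equation}
\label{eq:class}
\alpha(G)-\frac1{|G|}=\sum_i\Bigl(\alpha(H_i)-\frac1{|H_i|}\Bigr).
\end{equation}
The identity element contributes to $\alpha(H_i)$, so all summands are nonnegative
and $\alpha(H_i)\geq1/B$. If $|H_i|>2B$ then the $i$-th summand exceeds $1/(2B)$.
Hence the number $s$ of such indices is at most $2B$. Let $n_1\leq\dots\leq n_s$ be
the corresponding orders, and put $D=(2B)!$. Equation (\ref{eq:class}) takes the
form
\begin{equation}
\label{eq:fractions}
\frac1{n_1}+\dots+\frac1{n_s}=\frac1{|G|}+\frac aD,
\qquad a\in\ZZ,\quad n_i<|G|.
\end{equation}

We prove by induction on $s$ that (\ref{eq:fractions}) bounds $|G|$ in terms of $s$
and $D$. If $s=0$ then $|G|\leq D$. If $s>0$ then $a>0$, because $1/n_1>1/|G|$.
Hence $s/n_1\geq1/D$, that is, $n_1\leq sD$. Moving $1/n_1$ to the right hand side
gives an equation of the same form with $s-1$ terms and with denominator
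$Dn_1\leq sD^2$.
\end{proof}

\section{Almost fixed points}
\label{s:fixed}

The proof of \cite[Lemma 2.1]{M22} compares the sizes of the orbits with the
largest power of $p$ dividing $\chi(X)$, which is not bounded in terms of the
dimension. We use instead the fact that a fixed point set inherits a unipotent
action on cohomology. In this section manifolds may be disconnected, with
components of different dimensions, and actions need not be effective.

\begin{lemma}
\label{lemma:unipotent-fixed}
Let a finite group $P$ act on a compact manifold $X$ of dimension at most $n$, and
let $Z\leq P$ be a central subgroup of prime order $p$. If $H^*(X;\FF_p)$ is
$\ell$-unipotent, then $H^*(X^Z;\FF_p)$ is $(n+1)\ell$-unipotent.
\end{lemma}
\begin{proof}
We take coefficients in $\FF_p$. Since $Z$ is central, $P$ acts on the Borel
construction $EZ\times_ZX$ through the second factor, covering the identity on
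$BZ$. The Serre spectral sequence gives a filtration of $H^{n+1}_Z(X)$ whose
quotients are subquotients of $H^{n+1-j}(Z;H^j(X))$, for $0\leq j\leq n$.
By the periodic resolution for $Z$, each of these $P$-modules is a subquotient of
$H^j(X)$. So $H^{n+1}_Z(X)$ is $(n+1)\ell$-unipotent.

The action of $Z$ on $X\setminus X^Z$ is free, so $H^*_Z(X,X^Z)$ vanishes in degrees
greater than $n$. This gives isomorphisms of $P$-modules
$$H^{n+1}_Z(X)\simeq H^{n+1}_Z(X^Z)\simeq\bigoplus_{j=0}^nH^j(X^Z).$$
The lemma follows.
\end{proof}

\begin{lemma}
\label{lemma:rational}
Let a finite $p$-group $P$ act on a compact manifold $X$. If $H^*(X;\FF_p)$ is
$\ell$-unipotent, then each element of $P$ acts on $H^*(X;\QQ)$ with order at most
$2\ell$.
\end{lemma}
\begin{proof}
Let $\Lambda$ be the quotient of $H^*(X;\ZZ)$ by its torsion. Then
$\Lambda/p\Lambda$ is a subquotient of $H^*(X;\FF_p)$. Suppose that $g\in P$ acts on
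$\Lambda$ with order $p^a>1$. Let $\Lambda'\subseteq\Lambda$ be the kernel of
$\Phi(g)$, where $\Phi$ is the $p^a$-th cyclotomic polynomial, of degree
$f=p^{a-1}(p-1)$. This is a nonzero saturated sublattice, and it is projective over
the Dedekind ring $\ZZ[T]/(\Phi)$. Hence
$\Lambda'/p\Lambda'\subseteq\Lambda/p\Lambda$ is a nonzero free module over
$\FF_p[T]/(T-1)^f$, where $T$ acts as $g$. Since $(g-1)^\ell$ annihilates it, we
have $\ell\geq f\geq p^a/2$.
\end{proof}

\begin{theorem}
\label{thm:fixed}
For all $n,\ell,r$ there is a constant $c$ with the following property. Let $p$ be
any prime, and let $P$ be a finite $p$-group all of whose subgroups can be generated
by $r$ elements. Suppose that $P$ acts on a compact manifold $X$ of dimension at
most $n$, that $\chi(X)\neq0$, and that $H^*(X;\FF_p)$ is $\ell$-unipotent.
Then $[P:P_x]\leq c$ for some $x\in X$.
\end{theorem}
\begin{proof}
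We use induction on $n$. Let $N\leq P$ be the kernel of the action on $H^*(X;\QQ)$.
By Lemmas \ref{lemma:rational} and \ref{lemma:basic}(2) we have
$[P:N]\leq(2\ell)^{r+r^2}$. The group $N$ preserves each connected component of $X$.
Choose a component $X_0$ with $\chi(X_0)\neq0$, and let $\overline N$ be the image of
$N$ in $\Diff(X_0)$. If $\overline N$ is trivial, as happens when $n=0$, any point of
$X_0$ will do.

Otherwise let $Z\leq\overline N$ be a central subgroup of order $p$. Its fixed point
set $X_0^Z$ is a compact manifold of dimension less than $n$. The Euler
characteristic of $X_0^Z$ is the Lefschetz number of a generator of $Z$, which equals
$\chi(X_0)\neq0$. The $\overline N$-module $H^*(X_0;\FF_p)$ is $\ell$-unipotent, so
$H^*(X_0^Z;\FF_p)$ is $(n+1)\ell$-unipotent by Lemma \ref{lemma:unipotent-fixed}.
Now apply the induction hypothesis to the action of $\overline N$ on $X_0^Z$.
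\end{proof}

\section{Proofs of the theorems}
\label{s:proofs}

\subsection{Proof of Theorem \ref{thm:groups}}
We keep the notation of Section \ref{s:groups}. By Lemmas \ref{lemma:basic}(1) and
\ref{lemma:Fitting} it suffices to show that the simple groups in $\cC$ have bounded
order. Suppose that they do not.

For every $M$ there is some $f(M)>M$ such that each simple group in $\cC$ of order
greater than $M$ has a simple section $S$ with
$$M<|S|\leq f(M).$$
Indeed, choose $S$ of least order among the simple sections of order greater than
$M$. The nonabelian composition factors of the proper subgroups of $S$ have order at
most $M$. By Lemma \ref{lemma:Fitting} the group $S$ satisfies the hypothesis of
Theorem \ref{thm:minimal}, with $M'$ in place of $M$, and this bounds $|S|$.

Define $M_0=W!$ and $M_{j+1}=f(M_j)$. By a {\it chain of length $t$} we mean a
sequence $L_0\leq L_1\leq\dots\leq L_t$ of quasisimple groups in $\cC$ such that
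$$M_j<|L_j/Z(L_j)|\leq M_{j+1}\qquad\text{for every }j.$$
There are chains of every length. To see this, start with a simple group in $\cC$ of
order greater than $M_t$. It has a simple section with order in $(M_t,M_{t+1}]$, and
Lemma \ref{lemma:lift} provides $L_t$. In turn $L_t$ has a simple section with order
in $(M_{t-1},M_t]$, which provides $L_{t-1}\leq L_t$, and so on.

The order of $L_t$ is bounded in terms of $M_{t+1}$, so there are only finitely many
isomorphism classes of chains of each length. By K\"onig's lemma there is an infinite
chain $L_0\leq L_1\leq\cdots$. Its union $\Gamma$ is locally finite, and by (a) its
finite abelian subgroups can be generated by $r$ elements.
By Theorem \ref{thm:Shunkov}, $\Gamma$ has a locally soluble subgroup $\Gamma_0$ of
finite index, which we may take to be normal. Then $L_j\cap\Gamma_0$ is a soluble
normal subgroup of $L_j$, so it is contained in $Z(L_j)$. Hence
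$$M_j<|L_j/Z(L_j)|\leq[\Gamma:\Gamma_0]$$
for every $j$. This is impossible, because $M_j\to\infty$.

\subsection{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:Ghys}}
Let $G$ be as in Theorem \ref{thm:main}. By Corollary \ref{cor:class} it belongs to a
class $\cC(r,e)$ depending only on $n$. By Theorem \ref{thm:groups} we have
$[G:F(G)]\leq C_0$ for some $C_0$ depending only on $n$. If $H\leq G$ then
$H\cap F(G)$ is the direct product of its Sylow subgroups, so it can be generated by
$r$ elements. Its index in $H$ is at most $C_0$, so $H$ can be generated by $r+C_0$
elements. We may take $C(n)=r+C_0$.

Now let $G$ be any finite subgroup of $\Diff(X)$, with $X$ as in
Corollary \ref{cor:Ghys}. The kernel $G_0$ of the action on $H_*(X;\ZZ)$ has index at
most $m(X)$. The group $F(G_0)$ is nilpotent and normal in $G$, and its index is at
most $C(n)\,m(X)$.

\subsection{Proof of Theorem \ref{thm:Euler}}
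By the universal coefficient theorem $H^*(X;\FF_p)$ is $2$-unipotent for every prime
$p$. So (1) follows from Corollary \ref{cor:class} and Theorem \ref{thm:fixed}.

Let $P$ be a Sylow $p$-subgroup of $F(G)$, and choose $x$ as in (1). The derivative at
$x$ embeds $P_x$ in $\GL(n,\RR)$, so by Jordan's theorem $P_x$ has an abelian subgroup
of index bounded in terms of $n$. A finite abelian subgroup of $\GL(n,\RR)$ is
conjugate into $\SO(2)^a\times\{\pm1\}^b$ for some $a,b$ with $2a+b=n$. Consequently
$P$ has an abelian subgroup $A_p$ which can be generated by $\lfloor n/2\rfloor$
elements and satisfies $[P:A_p]\leq C_1$, where $C_1$ depends only on $n$.
If $p>C_1$ then $A_p=P$.

Since $F(G)$ is the direct product of its Sylow subgroups, $A=\prod_pA_p$ is abelian
and can be generated by $\lfloor n/2\rfloor$ elements. Finally
$[G:A]\leq C_0\,C_1^{C_1}$, which proves (2).

\end{document}
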